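\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\def\Rset{\mathbb{R}}
\def\Ex{\mathbb{E}}
\def\calA{\mathcal A}
\def\calH{\mathcal H}
\def\calK{\mathcal K}
\def\calU{\mathcal U}
\def\one{\mathbf 1}
\let\epsilon=\varepsilon

\title[Counting matchings deterministically]{Counting matchings deterministically in time $n^{O(\log n)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass{05C31, 05C70, 68W25, 82B20}

\begin{abstract}
Jerrum and Sinclair showed in 1989 that the number of matchings in a graph can be approximated in randomised polynomial time. Whether randomness is needed is a long-standing question. For $n$-vertex graphs of unrestricted degree, the best deterministic running time has been $n^{O(\log^2 n)}$, due to Yin and Zhang. We reduce this to $n^{O(\log n)}$. More generally, we approximate the monomer-dimer partition function with activities at most~$\lambda$, to relative error~$\epsilon$, in time $(n/\epsilon)^{O(1+\lambda\log(n/\epsilon))}$. For inverse-polynomial $\epsilon$ this is polynomial as soon as $\lambda=O(1/\log n)$, whatever the degrees.

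The main step is a dimension-free bound on the Taylor coefficients of the Heilmann--Lieb recursion, viewed as a function of the set of deleted vertices. It allows the recursion to be solved by kernel regression on a short list of paths, chosen deterministically.
\end{abstract}

\maketitle

\section{Introduction}

The monomer-dimer model describes diatomic molecules adsorbed on a surface. In combinatorial terms it is a weighted enumeration of the matchings in a graph. It was one of the first successes of the Markov chain approach to approximate counting, and it has since been a standard test of whether that approach can be matched by deterministic means.

Let $G=(V,E)$ be a simple graph with $n\geq2$ vertices, and give each edge $e$ a rational \emph{activity} $\lambda_e\in[0,\lambda]$. The \emph{partition function} is
$$
Z_G=\sum_{M}\ \prod_{e\in M}\lambda_e,
$$
where $M$ ranges over the matchings of~$G$. When every activity is~$1$, this is the number of matchings. We write $p_{G,v}=Z_{G-v}/Z_G$ for the probability that the vertex $v$ is unmatched. An \emph{$\epsilon$-approximation} of a positive number $Z$ is a rational $\hat Z>0$ with $|\log\hat Z-\log Z|\leq\epsilon$.

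Jerrum and Sinclair~\cite{JS} gave a fully polynomial randomised approximation scheme for $Z_G$, for each fixed~$\lambda$. It is open whether there is a deterministic one (an FPTAS). Bayati, Gamarnik, Katz, Nair and Tetali~\cite{BGKNT} found an FPTAS for graphs of bounded degree. Their algorithm relies on decay of correlations, which weakens as the degree grows, and on general graphs it takes time $\exp(O(\sqrt n\log^2n))$. That bound was recently replaced by a quasi-polynomial one.

\begin{theorem}[Yin--Zhang~\cite{YZ}]\label{thm:YZ}
If all activities equal $\lambda$, then an $\epsilon$-approximation of $Z_G$ can be computed deterministically in time $n^{O(\lceil\lambda\rceil\log^2(n/\epsilon))}$.
\end{theorem}

Here and in the theorems below, running times omit a factor polynomial in the length of the input, and all implied constants are absolute. Our main result removes a factor $\log n$ from the exponent.

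\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given a simple graph $G$ with activities at most $\lambda$ and given $\epsilon\in(0,1)$, computes an $\epsilon$-approximation of $Z_G$ in time
$$
(n/\epsilon)^{O(1+\lambda\log(n/\epsilon))}.
$$
In particular, the matchings of any graph can be counted to inverse-polynomial relative error in time $n^{O(\log n)}$.
\end{theorem}

Theorem~\ref{thm:main} falls short of an FPTAS at fixed activity, and that question remains open. It does give polynomial time when $\lambda=O(1/\log n)$ and $\epsilon$ is inverse-polynomial. The earlier deterministic polynomial-time algorithms that we know of for arbitrary graphs need $\lambda=O(1/\Delta)$, where $\Delta$ is the maximum degree. The two ranges are quite different: in a large clique with $\lambda=1/\log n$, almost every vertex is matched.

We deduce Theorem~\ref{thm:main} from a sharper statement about a single vertex, in which the degree of the polynomial in $n$ depends on neither the activity nor the accuracy.

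\begin{theorem}\label{thm:marginal}
There is a deterministic algorithm that, given a simple graph $G$ with activities at most~$\lambda$, a vertex $v$ and $\delta\in(0,1)$, computes a $\delta$-approximation of $p_{G,v}$ in time $n^{O(1)}\exp(O(\ell+\lambda\ell^2))$, where $\ell=\lceil\log_2((2+\lambda)/\delta)\rceil$.
\end{theorem}

For fixed $\lambda$, it follows that the free energy $n^{-1}\log Z_G$ of any graph can be found to within $\exp(-\sqrt{\log n})$ in deterministic polynomial time. Theorems~\ref{thm:main} and~\ref{thm:marginal} are obtained in Section~\ref{sec:extrapolation} by analytic continuation from the following special case, whose proof occupies most of the paper.

\begin{theorem}\label{thm:small}
There is an absolute constant $c>0$ with the following property. If $L$ is a positive integer and all activities are at most $c/L$, then an $e^{-L}$-approximation of $p_{G,v}$ can be computed deterministically in time $n^{O(1)}e^{O(L)}$.
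\end{theorem}

The starting point is the recursion of Heilmann and Lieb~\cite{HL}, which computes $p_{G,v}$ on Godsil's tree of self-avoiding paths~\cite{Godsil}. Several elements of our treatment come from Yin and Zhang~\cite{YZ}. We normalise the recursion by a mean-field fixed point, stop a path once its weight is large, measure errors in mean square along a Markov chain, and extrapolate from small positive activities. They store each message as a short sum of products, and compress these sums as the recursion unfolds. We compress the set of \emph{paths} instead, and recover the messages by regression. For this we need only know that the messages have small norm in a suitable Hilbert space. That is the content of Lemma~\ref{lem:series}, the main new ingredient.

The algorithmic tools are standard in other settings. Backward regression on sampled trajectories is used for optimal stopping~\cite{TVR}. Choosing the sample greedily so as to match a kernel mean is known as kernel herding~\cite{CWS,LLB}. The kernel that we use appears in learning theory in~\cite{SSS}.

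\subsubsection*{{\bf Related results}}
For bounded degree, an FPTAS also follows from the Heilmann--Lieb theorem by the interpolation method of Barvinok~\cite{Barvinok} and Patel and Regts~\cite{PR}. Sinclair, Srivastava, \v Stefankovi\v c and Yin~\cite{SSSY} replaced the degree bound by a bound on the connective constant. Yin and Zhang~\cite{YZ} gave FPTASes with degree-independent exponents for the hard-core and zero-field Ising models in their uniqueness regimes, with fixed slack.

For perfect matchings, Yi~\cite{Yi} found an FPTAS when the minimum degree exceeds $n/2$ by a linear amount. Dong and Jain~\cite{DJ} and Kudria, Luo and Majid~\cite{KLM} used the monomer-dimer model to approximate the permanent deterministically within $(1+\epsilon)^n$ and within a subexponential factor, respectively. On the randomised side, Chen, Chen and Zhang~\cite{CCZ} proved a covariance bound for matchings that does not involve the degree, and Miao and Yin~\cite{MY} used it to sample in near-linear time.

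\section{Notation}\label{sec:notation}

For $a\in\Rset^V$ and $S\subseteq V$ we write $a(S)=\sum_{v\in S}a_v$. The indicator vector of $S$ is $\one_S$, and $S+v$ means $S\cup\{v\}$. We set $\lambda_{uv}=0$ when $uv$ is not an edge.

Throughout, $\rho\in(0,1/10]$ is a small rational absolute constant, to be fixed in the proof of Lemma~\ref{lem:series}. The integer $\Lambda\geq2$ controls the accuracy, and $\gamma=\rho/\Lambda$. A \emph{system} is a symmetric non-negative rational matrix $P=(P_{uv})_{u,v\in V}$ with zero diagonal such that
\begin{equation}\label{eq:system}
\kappa_v:=1-\sum_uP_{vu}>0\qquad\text{and}\qquad P_{uv}\leq\gamma\kappa_u\kappa_v\qquad\text{for all }u,v\in V.
\end{equation}
We think of $P$ as a random walk that is killed at $v$ with probability $\kappa_v$. Since $\gamma\leq1$, we have $1\leq\kappa_v+(n-1)\kappa_v$, so $\kappa_v\geq1/n$. Put
$$
\sigma_v=\kappa_v+(P\kappa)_v\qquad\text{and}\qquad\tau_v=\lceil n\sigma_v\rceil/n.
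$$
Then $\kappa_v\leq\sigma_v\leq\tau_v\leq\min\{1,2\sigma_v\}$.

For $U\subseteq V$, let
$$
W(U)=\sum_M\ \prod_{uv\in M}P_{uv}\prod_{w\in U\text{ unmatched}}\kappa_w,
$$
where $M$ ranges over the matchings of the complete graph on $U$. For $v\notin S$, the \emph{message} at $(S,v)$ is $Y(S,v)=W(V\setminus(S+v))/W(V\setminus S)$. Classifying matchings by what happens at $v$ gives
\begin{equation}\label{eq:recursion}
Y(S,v)^{-1}=\kappa_v+\sum_{u\notin S+v}P_{vu}\,Y(S+v,u).
\end{equation}

Fix a root $v_0\in V$. A \emph{path} of length $j$ is a sequence $h=(v_0,\ldots,v_j)$ of distinct vertices. Its \emph{tip} is $v_j$ and its \emph{past} is $\{v_0,\ldots,v_{j-1}\}$. Its \emph{children} are the paths $hu$ obtained by appending a new vertex~$u$. When a single path is under discussion, $S$ and $v$ denote its past and its tip, and a function of $(S,v)$ is also regarded as a function of~$h$. The path of length $0$ is written~$h_0$.

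\section{The normalised recursion}

We first explain how a weighted graph gives rise to a system.

\begin{lemma}\label{lem:normalise}
Suppose all activities of $G$ are at most $\gamma/4$, and let $\eta\in(0,1/2]$. In time polynomial in the input length and $\log(1/\eta)$, we can compute a system $P$ and a positive rational vector $q$ such that
$$
\big|\log p_{G,v}-\log\big(q_vY(\emptyset,v)\big)\big|\leq4\eta n\qquad\text{for all }v\in V.
$$
\end{lemma}

\begin{proof}
The map $q\mapsto q'$ given by $q'_v=(1+\sum_u\lambda_{uv}q_u)^{-1}$ preserves $[1/n,1]^V$. In logarithmic coordinates, row $v$ of its Jacobian has absolute sum $1-q'_v\leq1-1/n$, so the map is a contraction in the maximum norm. After $O(n\log(n/\eta))$ iterations, each rounded to $O(\log(n/\eta))$ bits, we therefore have a vector $q$ for which
$$
x_v:=q_v^{-1}-\sum_u\lambda_{uv}q_u\in[1-\eta,1+\eta]\qquad\text{for all }v.
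$$
Set $P_{uv}=\lambda_{uv}q_uq_v$. Then $\kappa_v=q_vx_v\geq q_v/2$, which gives~\eqref{eq:system}. The quantity $W(U)/\prod_{u\in U}q_u$ is the partition function of $G[U]$ with an extra factor $x_w$ for each unmatched vertex~$w$. As $|\log x_w|\leq2\eta$, it is within a factor $e^{2\eta n}$ of $Z_{G[U]}$. Apply this with $U=V$ and $U=V\setminus\{v\}$.
\end{proof}

From now until the proof of Theorem~\ref{thm:small}, we work with a fixed system. The next lemma shows that a message is close to $1$ while $\kappa(S)$ is small compared with $1/\gamma$, however many vertices $S$ contains.

\begin{lemma}\label{lem:apriori}
For $v\notin S$ we have $1/b\leq Y(S,v)\leq b$, where $b=1+\gamma(1+\kappa(S))$.
\end{lemma}

\begin{proof}
We use downward induction on $|S|$. The messages on the right of~\eqref{eq:recursion}, if there are any, lie in $[1/b',b']$, where $b'=b+\gamma\kappa_v$. By~\eqref{eq:system}, their coefficients have sum between $1-\kappa_v-\gamma\kappa_v\kappa(S)$ and $1-\kappa_v$. Hence
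$$
Y(S,v)^{-1}\leq\kappa_v+(1-\kappa_v)b'\leq b-\kappa_v(b-1-\gamma)\leq b
$$
and
$$
Y(S,v)^{-1}\geq\kappa_v+\frac{1-\kappa_v-\gamma\kappa_v\kappa(S)}{b'}=\frac{1+\gamma\kappa_v(1+\kappa_v)}{b+\gamma\kappa_v}\geq\frac1b.\qedhere
$$
\end{proof}

The recursion may run for $n$ levels, so we cannot afford to lose a constant factor at each. As is usual in correlation decay arguments (see e.g.~\cite{SSSY}), we change coordinates. Our coordinate is chosen to make the recursion non-expansive in mean square. Let
$$
\Theta(t)=\exp(\tfrac14\sin t),\qquad t\in[-1,1].
$$
This function is increasing, it satisfies $\Theta(-t)=1/\Theta(t)$, and its image contains $[5/6,6/5]$.

\begin{lemma}\label{lem:nonexpansive}
Let $h$ be a path with $\tau(S)\leq\Lambda$. For each vector $t=(t_u)_{u\notin S+v}$ with entries in $[-1,1]$, there is a unique $\Psi_h(t)\in[-1,1]$ such that
\begin{equation}\label{eq:Psi}
\Theta(-\Psi_h(t))=\kappa_v+\sum_{u\notin S+v}P_{vu}\Theta(t_u).
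\end{equation}
Any two such vectors $t,t'$ satisfy
$$
(\Psi_h(t)-\Psi_h(t'))^2\leq\sum_{u\notin S+v}P_{vu}(t_u-t'_u)^2.
$$
\end{lemma}

\begin{proof}
The right-hand side of~\eqref{eq:Psi} is a convex combination of the numbers $\Theta(t_u)$, with weights $P_{vu}$, and the number $\kappa_v/(\kappa_v+(P\one_S)_v)$. The latter lies in $[1/(1+\rho),1]$ by~\eqref{eq:system}. So the combination lies in the image of $\Theta$, and $\Psi_h$ is well defined.

We have $\Theta'(t)^2=g(\Theta(t))$, where $g(y)=y^2(\frac1{16}-\log^2y)$. On the image of $\Theta$ the function $g$ is positive, and
$$
g''(y)=\tfrac18-2\log^2y-6\log y-2\leq\tfrac18+\tfrac32-2<0.
$$
Jensen's inequality, applied to the convex combination above, gives
$$
\sum_{u\notin S+v}P_{vu}\Theta'(t_u)^2\leq\Theta'(-\Psi_h(t))^2.
$$
Now $\partial\Psi_h/\partial t_u=-P_{vu}\Theta'(t_u)/\Theta'(-\Psi_h(t))$. By Cauchy--Schwarz, the derivative of $\Psi_h$ in a direction $d$ has absolute value at most $(\sum_uP_{vu}d_u^2)^{1/2}$. Integrate along the segment from $t$ to~$t'$.
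\end{proof}

If $\tau(S)\leq\Lambda+1$, then $b\leq1+2\rho\leq6/5$ in Lemma~\ref{lem:apriori}, so we may define $\theta(h)=\Theta^{-1}(Y(S,v))$. When $\tau(S)\leq\Lambda$, the recursion~\eqref{eq:recursion} reads $\theta(h)=\Psi_h\big((\theta(hu))_u\big)$. Our algorithm will aim at the \emph{truncated messages}, defined for every path by
$$
\theta^*(h)=\begin{cases}\Psi_h\big((\theta^*(hu))_u\big),&\text{if $\tau(S)\leq\Lambda$;}\\0,&\text{otherwise.}\end{cases}
$$
These lie in $[-1,1]$ and depend only on $(S,v)$.

\section{The geometry of typical paths}

In this section we put a Euclidean norm on $\Rset^V$ in which the past of almost every path lies in the unit ball. The row sums of $P$ are less than $1$, so its eigenvalues lie in $(-1,1)$, and the rational matrix
$$
\Gamma=\gamma^{-1}P(I+P)^{-1}P
$$
is positive semidefinite. Choose vectors $\xi_v$ with Gram matrix $\Gamma$, write $|\cdot|$ for their Euclidean norm, and put $\bar\xi_v=\sum_uP_{vu}\xi_u$. Since $\sum_{k\geq0}P^k\kappa$ is the all-ones vector, \eqref{eq:system} gives
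\begin{equation}\label{eq:diagonal}
|\xi_v|^2=\Gamma_{vv}\leq\gamma^{-1}\sum_{k\geq1}\sum_u(P^k)_{vu}P_{uv}\leq\kappa_v\sum_{k\geq1}(P^k\kappa)_v\leq\kappa_v.
\end{equation}
Let $\calH$ be the space $\Rset^V$ with inner product
$$
\langle z,z'\rangle=\frac1{4\Lambda}\sum_u\kappa_uz_uz'_u+\frac1{64\Lambda^2}\,z^{\mathsf T}\Gamma z'.
$$
For a path $h=(v_0,\ldots,v_j)$, set
$$
\zeta(h)=\sum_{i=0}^{j-1}(\xi_{v_{i+1}}-\bar\xi_{v_i}).
$$
We call $h$ \emph{live} if $\tau(S)\leq\Lambda$ and $|\zeta(h)|\leq6\Lambda$, and \emph{dead} otherwise. Note that $|\zeta(h)|^2$ is rational and can be computed from~$\Gamma$.

\begin{lemma}\label{lem:ball}
If $h$ is live then $\langle\one_S,\one_S\rangle\leq1/2$.
\end{lemma}

\begin{proof}
Let $x=\sum_{w\in S}\xi_w$ and $y=\sum_{w\in S}(\xi_w+\bar\xi_w)$. Summing $\xi_{v_i}+\xi_{v_{i+1}}$ along the path gives $2x+\xi_v-\xi_{v_0}=y+\zeta(h)$. Since $(P\one_S)_u\leq\gamma\kappa_u\kappa(S)$,
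$$
|y|^2=\gamma^{-1}(P\one_S)^{\mathsf T}(I+P)(P\one_S)\leq2\gamma^{-1}\sum_u(P\one_S)_u^2\leq2\kappa(S)\cdot(P\kappa)(S)\leq\sigma(S)^2\leq\Lambda^2.
$$
Thus $2|x|\leq\Lambda+6\Lambda+2\leq8\Lambda$, and $\langle\one_S,\one_S\rangle=\kappa(S)/(4\Lambda)+|x|^2/(64\Lambda^2)\leq1/2$.
\end{proof}

The walk rarely reaches a dead path. We need a certificate for this fact that survives when the walk is replaced by a short list of paths, so we use an explicit supermartingale. Its second part is a rational variant of one due to Pinelis~\cite{Pinelis}. Let $H(x)=(1+|x|^2/(4\Lambda^2))^\Lambda$, and define $\Pi=\Pi_1+\Pi_2$ by
$$
\Pi_1(h)=\Big(1-\frac{\kappa_v}2\Big)\prod_{w\in S}\Big(1+\frac{\tau_w}4\Big),\qquad\Pi_2(h)=H(\zeta(h))\prod_{w\in S}(1+\tau_w)^{-1}.
$$

\begin{lemma}\label{lem:potential}
We have $\Pi_1(h_0)\leq1$ and $\Pi_2(h_0)=1$. For every path $h$:
\begin{itemize}
\item[(i)] $\sum_{u\notin S+v}P_{vu}\Pi_i(hu)\leq\Pi_i(h)$ for $i=1,2$;
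\item[(ii)] if $\tau(S)>\Lambda$ then $\Pi_1(h)\geq\frac12e^{\Lambda/5}$, and if $h$ is dead then $\Pi(h)\geq\frac12e^{\Lambda/5}$;
\item[(iii)] if $h$ is live then $\Pi(h)\leq2\cdot10^\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
The values at $h_0$ are immediate. For (i) with $i=1$, observe that
$$
\sum_uP_{vu}(1-\kappa_u/2)=1-\kappa_v/2-\sigma_v/2\leq(1-\kappa_v/2)(1-\sigma_v/2),
$$
while $1+\tau_v/4\leq1+\sigma_v/2$.

For $i=2$, let $d$ be the random vector equal to $\xi_u-\bar\xi_v$ with probability $P_{vu}$, for each $u\in V$, and equal to $-\bar\xi_v$ with probability~$\kappa_v$. By~\eqref{eq:diagonal}, we have $\Ex d=0$, $|d|\leq2$ and $\Ex|d|^2\leq\sigma_v$. The gradient of $\log H$ has norm at most $1/2$, and its Hessian is at most $I/(2\Lambda)$. Hence the Hessian of $H$ is at most $\frac12HI$, and $H(x+sd)\leq eH(x)$ for $0\leq s\leq1$. Taylor's theorem gives
$$
\Ex H(x+d)\leq(1+e\sigma_v/4)H(x)\leq(1+\tau_v)H(x).
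$$
Take $x=\zeta(h)$, and discard the outcomes that do not correspond to children of~$h$.

The first claim of (ii) follows from $1+t/4\geq e^{t/5}$ for $t\in[0,1]$. If $h$ is dead and $\tau(S)\leq\Lambda$, then $H(\zeta(h))>10^\Lambda$, so $\Pi_2(h)>(10/e)^\Lambda>e^{\Lambda}$. Finally, a live path has $\Pi_1(h)\leq e^{\Lambda/4}$ and $\Pi_2(h)\leq10^\Lambda$.
\end{proof}

As a first application, we bound the effect of truncation.

\begin{lemma}\label{lem:truncation}
We have $(\theta(h_0)-\theta^*(h_0))^2\leq2e^{-\Lambda/5}$.
\end{lemma}

\begin{proof}
We claim that $(\theta(h)-\theta^*(h))^2\leq2e^{-\Lambda/5}\Pi_1(h)$ whenever $\tau(S)\leq\Lambda+1$. If $\tau(S)>\Lambda$, then the left-hand side is at most $1$, and Lemma~\ref{lem:potential}(ii) applies. Otherwise the claim follows from the claim for the children of $h$, by Lemmas~\ref{lem:nonexpansive} and~\ref{lem:potential}(i).
\end{proof}

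\section{Messages as power series of bounded norm}\label{sec:series}

A real formal power series $F$ in the variables $(z_u)_{u\in V}$ can be written uniquely as $F(z)=\sum_{j\geq0}\langle F_j,z^{\otimes j}\rangle$, where $F_j$ is a symmetric tensor in the Hilbert space $\calH^{\otimes j}$. We write $|F_j|$ for its norm in that space. Let $\calA$ be the real Hilbert space of series for which
$$
\|F\|^2:=\sum_{j\geq0}(j+1)^2|F_j|^2<\infty.
$$
By Cauchy--Schwarz, $\sum_j|F_j|\leq\frac32\|F\|$. Hence each $F\in\calA$ converges absolutely on the closed unit ball of $\calH$, and evaluation at a point of the ball is continuous and respects products.

We regard the coordinates $z_u$ as elements of $\calA$. We also need the linear forms $\varphi_v=\big((I+P)^{-1}Pz\big)_v$, which satisfy
\begin{equation}\label{eq:phi}
\kappa_v\varphi_v+\sum_uP_{vu}(\varphi_v+\varphi_u-z_u)=0.
\end{equation}

\begin{lemma}\label{lem:algebra}
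For all $F,F'\in\calA$, all families $(F^u)_{u\in V}$ in $\calA$, and all $v\in V$:
\begin{itemize}
\item[(i)] $\|FF'\|\leq3\|F\|\,\|F'\|$;
\item[(ii)] $\big\|\sum_uP_{vu}z_uF^u\big\|^2\leq16\rho\kappa_v\sum_uP_{vu}\|F^u\|^2$;
\item[(iii)] $\|\varphi_v\|\leq20\sqrt{\rho\kappa_v}$.
\end{itemize}
\end{lemma}

\begin{proof}
Symmetrisation is an orthogonal projection, so $|(FF')_k|\leq\sum_{i+j=k}|F_i|\,|F'_j|$. Using $k+1\leq(i+1)+(j+1)$ and Young's convolution inequality, we obtain
$$
\|FF'\|\leq\|F\|\sum_j|F'_j|+\|F'\|\sum_i|F_i|,
$$
which gives (i).

Let $e_u$ be the linear form $\sqrt{\kappa_u/(4\Lambda)}\,z_u$. Since $\sum_ue_u(z)^2\leq\langle z,z\rangle$, the map $a\mapsto\sum_ua_ue_u$ from $\ell^2(V)$ to $\calH^*\cong\calH$ is a contraction. So is its tensor product with the identity on $\calH^{\otimes j}$. Raising the degree by one at most doubles the weight $j+1$, and therefore $\|\sum_ue_uF^u\|^2\leq4\sum_u\|F^u\|^2$ for every family $(F^u)$. Rescaling the family gives
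$$
\Big\|\sum_uP_{vu}z_uF^u\Big\|^2\leq16\Lambda\sum_u\frac{P_{vu}^2}{\kappa_u}\|F^u\|^2,
$$
and (ii) follows from $P_{vu}/\kappa_u\leq\gamma\kappa_v$.

For (iii), write $\varphi_v=(Pz)_v-\gamma(\Gamma z)_v$. The first term has norm at most $4\sqrt{\rho\kappa_v}$ by (ii). By~\eqref{eq:diagonal}, we have $(\Gamma z)_v^2\leq\Gamma_{vv}\,z^{\mathsf T}\Gamma z\leq64\Lambda^2\kappa_v\langle z,z\rangle$. So the second term has norm at most $16\rho\sqrt{\kappa_v}$.
\end{proof}

By (i), analytic functions such as $\exp$ can be applied to elements of $\calA$, with estimates that do not depend on the system. We now solve the recursion inside~$\calA$. Two features of the proof keep the norm bounded over many levels. Dividing by $e^{\varphi_v}$ removes the first-order effect of~$z$. The remaining perturbation is then paid for by killing, together with the gain in Jensen's inequality for a strongly convex function that is invariant under inversion.

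\begin{lemma}\label{lem:series}
If the absolute constant $\rho$ is small enough, then for every $v\in V$ and $a\in[0,\Lambda]$ there is $F^{v,a}\in\calA$ with $\|F^{v,a}\|\leq1$ such that
$$
F^{v,a}(\one_S)=\theta^*(h)
$$
for every live path $h$ whose tip is $v$ and whose past $S$ satisfies $\tau(S)=a$.
\end{lemma}

\begin{proof}
We choose a small absolute constant $r\leq1/100$ first, and $\rho$ afterwards. The constants implied by $O(\cdot)$ depend on neither. For invertible $X\in\calA$, let
$$
B(X)=\|X-1\|^2+\|X^{-1}-1\|^2,
$$
so that $B(X)=B(X^{-1})$. Every element of the ball $\calU=\{X:\|X-1\|\leq r\}$ is invertible, and $B$ is $O(1)$-Lipschitz on~$\calU$. The second derivative of $\|X^{-1}-1\|^2$ at $X\in\calU$ in a direction $F$ is
$$
2\|X^{-2}F\|^2+4\langle X^{-1}-1,X^{-3}F^2\rangle_{\calA}\geq(2-O(r))\|F\|^2.
$$
So for small $r$ the second term of $B$ is convex on $\calU$. Applying the variance identity to the first term, we see that any random element $X$ of $\calU$ with finite range satisfies
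\begin{equation}\label{eq:jensen}
B(\Ex X)\leq\Ex B(X)-\Ex\|X-\Ex X\|^2.
\end{equation}

Fix $a$. For $T\subseteq V$ and $v\notin T$, define a series $Y_{T,v}$ as follows. If $a+\tau(T)>\Lambda$ then $Y_{T,v}=1$. Otherwise
\begin{equation}\label{eq:formal}
Y_{T,v}^{-1}=\kappa_v+\sum_{u\notin T+v}P_{vu}(1-z_u)Y_{T+v,u}.
\end{equation}
Put $X_{T,v}=e^{-\varphi_v}Y_{T,v}$. We prove, by downward induction on $|T|$, that $X_{T,v}$ is a well-defined invertible element of $\calA$ and that
\begin{equation}\label{eq:hypothesis}
B(X_{T,v})\leq\beta(1-\kappa_v/2),\qquad\text{where }\beta=r^2/4.
\end{equation}
Note that \eqref{eq:hypothesis} implies $\|X_{T,v}-1\|\leq r/2$. If $a+\tau(T)>\Lambda$, then $B(X_{T,v})=O(\rho)$ by Lemma~\ref{lem:algebra}(iii), and \eqref{eq:hypothesis} holds for small~$\rho$.

Suppose then that $a+\tau(T)\leq\Lambda$. Write $X_u=X_{T+v,u}$ for $u\notin T+v$, and set $X_u=1$ for the other vertices. Let $X$ be the random element equal to $X_u$ with probability $P_{vu}$ and equal to $1$ with probability~$\kappa_v$. Put $\bar X=\Ex X$ and
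$$
D^2=\Ex\|X-\bar X\|^2=\kappa_v\|1-\bar X\|^2+\sum_uP_{vu}\|X_u-\bar X\|^2.
$$
By~\eqref{eq:jensen} and the induction hypothesis,
\begin{equation}\label{eq:mean}
B(\bar X)\leq\beta(1-\kappa_v/2)-\beta\sigma_v/2-D^2.
\end{equation}
Let $\psi_u=\varphi_v+\varphi_u$. Lemma~\ref{lem:algebra}(iii) gives $\|\psi_u\|=O(1)$ and $\sum_uP_{vu}\|\psi_u\|^2=O(\rho\sigma_v)$. The right-hand side of~\eqref{eq:formal}, multiplied by $e^{\varphi_v}$, is
$$
Q=\kappa_ve^{\varphi_v}+\sum_{u\notin T+v}P_{vu}(1-z_u)e^{\psi_u}X_u.
$$
Write $F\approx F'$ to mean that $\|F-F'\|=O(\rho\sigma_v+\sqrt{\rho\sigma_v}\,D)$. We claim that $Q\approx\bar X$.

First, $\sum_{u\in T}P_{vu}\leq\gamma\kappa_v\kappa(T)\leq\rho\kappa_v$ and $P_{vv}=0$. By Lemma~\ref{lem:algebra}(ii), extending the sum in $Q$ to all $u\in V$ therefore changes it by $O(\rho\kappa_v)$ in norm. The resulting expression has three parts. Since $\sqrt{\kappa_v}\,\|1-\bar X\|\leq D$,
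$$
\kappa_ve^{\varphi_v}\approx\kappa_v+\kappa_v\varphi_v\approx\kappa_v+\bar X\kappa_v\varphi_v.
$$
Expanding the exponential and then using Cauchy--Schwarz,
$$
\sum_uP_{vu}e^{\psi_u}X_u\approx\sum_uP_{vu}X_u+\sum_uP_{vu}\psi_uX_u\approx\sum_uP_{vu}X_u+\bar X\sum_uP_{vu}\psi_u.
$$
Lastly, $\sum_uP_{vu}\|e^{\psi_u}X_u-\bar X\|^2=O(\rho\sigma_v+D^2)$, so Lemma~\ref{lem:algebra}(ii) gives
$$
\sum_uP_{vu}z_ue^{\psi_u}X_u\approx\bar X\sum_uP_{vu}z_u.
$$
Combining these estimates with~\eqref{eq:phi}, we find
$$
Q\approx\bar X+\bar X\Big(\kappa_v\varphi_v+\sum_uP_{vu}(\psi_u-z_u)\Big)=\bar X,
$$
as claimed.

Since $D\leq1$, we have $\|Q-\bar X\|=O(\sqrt\rho)$, which is at most $r/2$ for small~$\rho$. Then $Q\in\calU$, so $X_{T,v}=Q^{-1}$ is well defined. By~\eqref{eq:mean} and the Lipschitz property of~$B$,
$$
B(X_{T,v})=B(Q)\leq\beta(1-\kappa_v/2)-\beta\sigma_v/2-D^2+O(\rho\sigma_v+\sqrt{\rho\sigma_v}\,D).
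$$
The last two terms together are at most $O(\rho\sigma_v)$, whatever the value of~$D$. For small $\rho$ this is at most $\beta\sigma_v/2$, and the induction is complete.

Now let $h$ be a live path with past $S$, tip $v$ and $\tau(S)=a$. By Lemma~\ref{lem:ball}, we may evaluate all our series at $z=\one_S$. The factor $1-z_u$ in~\eqref{eq:formal} then deletes exactly the terms with $u\in S$. Comparing with~\eqref{eq:Psi}, downward induction gives $Y_{T,w}(\one_S)=\Theta(\theta^*(S\cup T,w))$ for every extension of $h$ with past $S\cup T$ and tip $w$, where $T\cap S=\emptyset$. In particular, $Y_{\emptyset,v}(\one_S)=\Theta(\theta^*(h))$.

For small $\rho$, \eqref{eq:hypothesis} and Lemma~\ref{lem:algebra}(iii) give $Y_{\emptyset,v}\in\calU$. The function $\Theta^{-1}(y)=\arcsin(4\log y)$ is analytic near $y=1$ and vanishes there. So for small $r$, its Taylor series defines an element $F^{v,a}=\Theta^{-1}(Y_{\emptyset,v})$ of $\calA$ with norm $O(r)\leq1$. This element has the required values.
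\end{proof}

\section{The algorithm for small activities}

The \emph{cell} of a live path is the pair $(v,\tau(S))$. Since $\tau(S)$ is a multiple of $1/n$, there are at most $N=n(n\Lambda+1)$ cells. Let $\calK$ be the orthogonal sum of copies of $\bigoplus_{j\geq0}\calH^{\otimes j}$, one for each cell. For a live path $h$, let $\Phi(h)\in\calK$ be the vector $(\one_S^{\otimes j})_{j\geq0}$, placed in the copy belonging to the cell of~$h$. Thus
\begin{equation}\label{eq:kernel}
\langle\Phi(h),\Phi(h')\rangle=\begin{cases}\big(1-\langle\one_S,\one_{S'}\rangle\big)^{-1},&\text{if $h$ and $h'$ have the same cell;}\\0,&\text{otherwise,}\end{cases}
\end{equation}
where $S'$ is the past of~$h'$. These inner products are rational and easy to compute, and $|\Phi(h)|^2\leq2$ by Lemma~\ref{lem:ball}. For $f\in\calK$ we write $f(h)=\langle f,\Phi(h)\rangle$. Collecting the coefficients of the series in Lemma~\ref{lem:series}, we obtain $f^*\in\calK$ such that
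\begin{equation}\label{eq:fstar}
|f^*|^2\leq N\qquad\text{and}\qquad f^*(h)=\theta^*(h)\text{ for every live }h.
\end{equation}
The vector $f^*$ appears only in the analysis. The algorithm works with~\eqref{eq:kernel} alone.

We thin out lists of paths by the greedy form of Maurey's approximation lemma (compare~\cite{Jones} and~\cite{YZ}). The proof is short, so we include it.

\begin{lemma}\label{lem:greedy}
Let $w_1,\ldots,w_s$ be vectors of norm at most $R$ in a Hilbert space, given by their rational Gram matrix, and let $w_0=0$. Let $\bar w=\sum_{i=1}^sp_iw_i$, where the $p_i$ are non-negative rationals with sum at most~$1$. In time polynomial in $m$ and the input length, we can find $i_1,\ldots,i_m\in\{0,\ldots,s\}$ such that
$$
\Big|\frac1m\sum_{t=1}^mw_{i_t}-\bar w\Big|\leq\frac R{\sqrt m}.
$$
\end{lemma}

\begin{proof}
Put $p_0=1-\sum_{i\geq1}p_i$. For any vector $x$, we have $\sum_{i\geq0}p_i|x+w_i-\bar w|^2\leq|x|^2+R^2$. Choose $i_1,i_2,\ldots$ in turn, with $i_k$ minimising $|\sum_{t\leq k}(w_{i_t}-\bar w)|^2$. This quantity increases by at most $R^2$ at each step.
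\end{proof}

Set
$$
\mu=\frac{2^{-\Lambda}}{n(N+2)},\qquad R=3\cdot10^\Lambda\qquad\text{and}\qquad m=25R^2\mu^{-4}.
$$
For a measure $\nu$ on paths, let $\nu P$ be the measure that gives mass $\nu(h)P_{vu}$ to each child $hu$ of each path~$h$. The algorithm makes two passes.

\emph{Forward pass.} We construct measures $\nu_0,\ldots,\nu_n$. Each $\nu_j$ consists of at most $m$ atoms of mass $1/m$, placed on live paths of length $j$, with repetitions allowed. All $m$ atoms of $\nu_0$ are placed on~$h_0$. To a live path $h$ we attach the vector
$$
w(h)=\big(\Phi(h)\otimes\Phi(h),\ \Pi(h)\big)\in(\calK\otimes\calK)\oplus\Rset,
$$
which has norm at most $R$ by Lemma~\ref{lem:potential}(iii). Given $\nu_j$, apply Lemma~\ref{lem:greedy} to the vectors $w(h)$ of the live paths in the support of $\nu_jP$, with weights $(\nu_jP)(h)$. Each non-zero index chosen gives one atom of $\nu_{j+1}$. Then
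\begin{equation}\label{eq:herding}
\Big|\int w\,d\nu_{j+1}-\int_{\mathrm{live}}w\,d(\nu_jP)\Big|\leq\frac R{\sqrt m}=\frac{\mu^2}5.
\end{equation}
There are no paths of length $n$, so $\nu_n=0$.

\emph{Backward pass.} We construct $f_n,\ldots,f_0\in\calK$, starting from $f_n=0$. Suppose $f_{j+1}$ is known. For a live path $h'$, let $\hat f_{j+1}(h')$ be the point of $[-1,1]$ nearest to $f_{j+1}(h')$. For a dead path, let $\hat f_{j+1}(h')=0$. For each $h$ in the support of $\nu_j$, compute a dyadic rational $y_j(h)\in[-1,1]$ with $O(\log(1/\mu))$ bits that is within $\mu/4$ of
$$
\Psi_h\big((\hat f_{j+1}(hu))_u\big).
$$
Let $f_j$ be the minimiser over $\calK$ of
$$
J_j(f)=\int(f-y_j)^2\,d\nu_j+\mu|f|^2.
$$
The output is $f_0(h_0)$.

\begin{lemma}\label{lem:algorithm}
The algorithm runs in time $e^{O(\Lambda)}$ times a polynomial in $n$ and the bit length of~$P$. Its output satisfies $|f_0(h_0)-\theta(h_0)|\leq5e^{-\Lambda/10}$.
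\end{lemma}

\begin{proof}
We have $m=n^{O(1)}e^{O(\Lambda)}$, and each use of Lemma~\ref{lem:greedy} involves at most $mn$ vectors. If $h^1,h^2,\ldots$ are the atoms of $\nu_j$, then $f_j=\sum_i\alpha_i\Phi(h^i)$, where $(K+m\mu I)\alpha=(y_j(h^i))_i$ and $K$ is the Gram matrix given by~\eqref{eq:kernel}. This system is non-singular, and we solve it exactly. The masses are reset to $1/m$ and the values $y_j$ are rounded at every level, so bit lengths do not accumulate. The only inexact step is the evaluation of $\Psi_h$, which involves $\Theta$ and $\Theta^{-1}$ on intervals where both are Lipschitz. This gives the time bound.

Let $d_{j+1}$ be the mass that $\nu_jP$ gives to dead paths. By Lemma~\ref{lem:potential}(i) and (ii), and the last coordinate of~\eqref{eq:herding},
$$
\tfrac12e^{\Lambda/5}d_{j+1}+\int\Pi\,d\nu_{j+1}\leq\int\Pi\,d\nu_j+\mu^2/5.
$$
Summing over $j$ and using $\Pi(h_0)\leq2$, we obtain $\sum_jd_j\leq6e^{-\Lambda/5}$.

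Let $E_j=\int(f_j-\theta^*)^2\,d\nu_j$. Since $J_j$ is quadratic with minimiser $f_j$, and using~\eqref{eq:fstar},
\begin{equation}\label{eq:ridge}
E_j+\mu|f_j-f^*|^2=J_j(f^*)-J_j(f_j)\leq\int(\theta^*-y_j)^2\,d\nu_j+\mu N
\end{equation}
for $j<n$. The right-hand side is at most $5$, so $|f_j-f^*|^2\leq5/\mu$. This bound also holds for $j=n$.

Next we estimate the integral in~\eqref{eq:ridge}. Rounding changes the integrand by at most~$\mu$. Moving a number to the nearest point of $[-1,1]$ does not increase its distance from $\theta^*$, and $(\hat f_{j+1}-\theta^*)^2\leq1$ on dead paths. So Lemma~\ref{lem:nonexpansive} gives
$$
\int(\theta^*-y_j)^2\,d\nu_j\leq\mu+d_{j+1}+\int_{\mathrm{live}}(f_{j+1}-\theta^*)^2\,d(\nu_jP).
$$
With $g=f_{j+1}-f^*$, the last integrand is $\langle g\otimes g,\Phi(h)\otimes\Phi(h)\rangle$. This is a linear functional of $w(h)$ of norm $|g|^2\leq5/\mu$. By~\eqref{eq:herding}, the last integral is therefore at most $E_{j+1}+\mu$. (The bound~\eqref{eq:herding} controls all linear functionals at once, so it does not matter that $g$ depends on $\nu_{j+1}$.) Substituting into~\eqref{eq:ridge},
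$$
E_j\leq E_{j+1}+d_{j+1}+\mu(N+2).
$$
Since $E_n=0$, we conclude that
$$
(f_0(h_0)-\theta^*(h_0))^2=E_0\leq6e^{-\Lambda/5}+2^{-\Lambda}\leq7e^{-\Lambda/5}.
$$
The result follows from Lemma~\ref{lem:truncation}, as $\sqrt7+\sqrt2<5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Take $c=\rho/80$ and $\Lambda=10L+10$, so that all activities are at most $\gamma/4$. Apply Lemma~\ref{lem:normalise} with $\eta=3^{-L}/(16n)$, and run the algorithm above with root $v_0=v$. Since $\log Y(\emptyset,v)=\frac14\sin\theta(h_0)$, Lemma~\ref{lem:algorithm} gives
$$
\big|\log p_{G,v}-\log q_v-\tfrac14\sin f_0(h_0)\big|\leq\tfrac14e^{-L}+\tfrac54e^{-L-1}\leq\tfrac34e^{-L}.
$$
We output a $\frac14e^{-L}$-approximation of $q_v\exp(\frac14\sin f_0(h_0))$.
\end{proof}

\section{Arbitrary activities}\label{sec:extrapolation}

It remains to pass from small activities to large ones. As in~\cite{YZ}, we extrapolate from approximate values at positive points, relying on the Heilmann--Lieb zero-free region. We begin with the analytic statement.

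\begin{lemma}\label{lem:extrapolate}
Let $f$ be holomorphic on the open unit disc, with $|\operatorname{Im}f|\leq\pi/2$. Let $A\geq1$, let $J$ be a positive integer, and put $k=10J$. Suppose that the polynomial $\sum_{j\leq k}b_jw^j$ is within $e^{-4k}$ of $f$ at each of the points $w_i=i/(10k)$, $0\leq i\leq k$. Then
$$
\Big|f(w)-\sum_{j\leq J}b_jw^j\Big|\leq8Ae^{-J/A}\qquad\text{whenever }|w|\leq1-1/A.
$$
\end{lemma}

\begin{proof}
Write $f(w)=\sum_ja_jw^j$. Taking Fourier coefficients of $\operatorname{Im}f$ on circles shows that $|a_j|\leq\pi$ for $j\geq1$. Hence $|f-a_0|\leq\pi$ on the circle of radius~$1/2$. Let $g$ be the polynomial of degree at most $k$ that agrees with $f$ at the points~$w_i$. Hermite's remainder formula on that circle gives, for $|w|\leq1/10$,
$$
|f(w)-g(w)|\leq\frac12\cdot\frac\pi{2/5}\cdot\Big(\frac{1/5}{2/5}\Big)^{k+1}\leq2\cdot2^{-k}.
$$
For the same $w$, the absolute values of the Lagrange basis polynomials sum to at most
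$$
\sum_{i=0}^k\frac{(2k)^k}{i!\,(k-i)!}=\frac{(4k)^k}{k!}\leq(4e)^k.
$$
Since $(4e)^ke^{-4k}\leq2^{-k}$, the given polynomial is within $3\cdot2^{-k}$ of $f$ on the disc $|w|\leq1/10$. By Cauchy's estimates, $|a_j-b_j|\leq3\cdot2^{-k}10^j$. For $|w|\leq1-1/A$, the error in the statement is thus at most
$$
\sum_{j\leq J}3\cdot2^{-k}10^j+\sum_{j>J}\pi(1-1/A)^j\leq4\cdot100^{-J}+\pi Ae^{-J/A}\leq8Ae^{-J/A}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:marginal}]
For $u\in U\subseteq V$ and complex $x$ with $\operatorname{Re}x>0$, define recursively
$$
R_{U,u}(x)=x+\sum_{u'\in U\setminus\{u\}}\frac{\lambda_{uu'}}{R_{U\setminus\{u\},u'}(x)}.
$$
Inversion preserves the right half-plane. So, as Heilmann and Lieb~\cite{HL} observed, each $R_{U,u}$ is holomorphic there and has positive real part. For real $x>0$, let $G_x$ be $G$ with its activities divided by~$x^2$. The numbers $R_{U,u}(x)/x$ and $1/p_{G_x[U],u}$ satisfy the same recursion, so $R_{V,v}(x)=x/p_{G_x,v}$.

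Let $a$ be a large absolute integer constant, and set
$$
A=a^2\lceil1+\lambda\ell\rceil,\qquad J=aA\ell\qquad\text{and}\qquad k=10J.
$$
The function
$$
f(w)=\log R_{V,v}\Big(A\,\frac{1+w}{1-w}\Big),
$$
with the principal logarithm, is holomorphic on the unit disc and has $|\operatorname{Im}f|\leq\pi/2$. At the point $w_*=(1-A)/(1+A)$ we have $f(w_*)=-\log p_{G,v}$, and $|w_*|\leq1-1/A$.

Each point $w_i$ of Lemma~\ref{lem:extrapolate} corresponds to a rational $x\geq A$. The activities of $G_x$ are at most $\lambda/A^2$, and
$$
5k\cdot\frac\lambda{A^2}=\frac{50a\lambda\ell}A\leq\frac{50}a\leq c
$$
for large~$a$. So Theorem~\ref{thm:small}, with $L=5k$, lets us compute a rational within $e^{-4k}$ of $f(w_i)$. We interpolate these $k+1$ values exactly, truncate the resulting polynomial at degree $J$, and evaluate it at~$w_*$. Since $A\leq a^2\ell(2+\lambda)\leq a^2\ell2^\ell\delta$, Lemma~\ref{lem:extrapolate} bounds the error by
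$$
8Ae^{-a\ell}\leq8a^2\ell\,2^\ell e^{-a\ell}\,\delta\leq\delta/2,
$$
again for large~$a$. Exponentiating to sufficient precision gives a $\delta$-approximation of $p_{G,v}$. The running time is $n^{O(1)}e^{O(k)}$, and $k=O(\ell+\lambda\ell^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\lambda>n$, compute $Z_G$ exactly in time $2^{O(n)}$ by dynamic programming over vertex subsets. Otherwise, list the vertices as $u_1,\ldots,u_n$ and let $G_i=G[\{u_i,\ldots,u_n\}]$. Then $Z_G=\prod_ip_{G_i,u_i}^{-1}$, and the last factor is~$1$. Apply Theorem~\ref{thm:marginal} to each of the other factors with $\delta=\epsilon/n$, so that $\ell=O(\log(n/\epsilon))$.
\end{proof}

\section{Concluding Remarks}

The main open question is still whether there is an FPTAS for counting matchings in all graphs. By the argument of Section~\ref{sec:extrapolation}, it would be enough to prove Theorem~\ref{thm:small} for activities up to a small absolute constant, in place of $c/L$. Our proof needs $\gamma\Lambda$ to be small so that one power series for each cell covers all live paths. At constant activity the pasts of these paths occupy a much larger region of the same space. Is there an efficiently computable kernel in which the truncated messages then have norm $n^{O(1)}e^{O(\Lambda)}$, and whose diagonal obeys the same bound?

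A second question concerns the dependence on the activity. The Jerrum--Sinclair algorithm is polynomial in $\lambda$, and this is what lets it count perfect matchings in many graphs. Theorem~\ref{thm:marginal} is exponential in~$\lambda$. Can $Z_G$ be approximated deterministically in quasi-polynomial time when $\lambda$ is polynomial in~$n$?

\end{document}
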